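\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{On the Maximal Deviation from the Limit Shape\\ for Jack Measures and Their Growth Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a tight error, the uniform distance between a random Young diagram with $n$ boxes and the Logan--Shepp--Vershik--Kerov curve. Under the Jack measure with any fixed parameter, this distance is $\frac1\pi(\log n-\frac32\log\log n)+O_{\PP}(1)$. Its maximum over the first $n$ steps of Kerov's growth process is $\frac{\sqrt2}\pi(\log n-\frac34\log\log n)+O_{\PP}(1)$. Both results include the edges of the diagram and cover the Plancherel measure. The proofs use zero-bias couplings for the steps of the growth process, which give a comparison inequality between the maximum of a vector martingale and that of a Gaussian vector.
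\end{abstract}

\section{Introduction and main results}

Let $\lambda$ be a partition of $n$, and let $\dim(\lambda)$ count the standard Young tableaux of shape $\lambda$. The weights $\dim(\lambda)^2/n!$ form the Plancherel measure. It is the case $\alpha=1$ of the Jack$_\alpha$ measure, defined for $\alpha>0$ by
\[
\PP_\alpha(\{\lambda\})=\frac{\alpha^n n!}{\prod_{\square\in\lambda}\big(\alpha\,\mathrm{arm}(\square)+\mathrm{leg}(\square)+1\big)\big(\alpha\,\mathrm{arm}(\square)+\mathrm{leg}(\square)+\alpha\big)}.
\]
These measures are discrete analogues of the Gaussian $\beta$-ensembles, with $\beta=2/\alpha$.

Put $a=\sqrt\alpha$ and $b=1/\sqrt\alpha$. Draw the box in row $i$ and column $j$ as the rectangle $[(j-1)a,ja]\times[(i-1)b,ib]$ in the $(x,y)$-plane. In the coordinates $u=x-y$, $v=x+y$, the outer boundary of $\lambda$, continued along the two axes, is the graph of a function $\omega_\lambda(u)$ with slopes $\pm1$. This function is called the profile. Let
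\[
G_\lambda(z)=\frac{\prod_{y}(z-y)}{\prod_{x}(z-x)},
\]
where $x$ and $y$ run over the points of local minimum and local maximum of $\omega_\lambda$. The residues of $G_\lambda$ are positive and add up to one. Kerov's growth process starts from the empty diagram $\lambda(0)$, and obtains $\lambda(k+1)$ by adding a box at the local minimum $x$ with probability equal to the residue of $G_{\lambda(k)}$ at $x$. \citet{K00} proved that $\lambda(k)$ has the Jack$_\alpha$ distribution for every $k$. The path $(\lambda(0),\dots,\lambda(n))$ is a random standard Young tableau. For $\alpha=1$ it is distributed as the Robinson--Schensted recording tableau of a uniform permutation.

Write $\omega_k=\omega_{\lambda(k)}$ and $\Omega_t(u)=\sqrt t\,\Omega(u/\sqrt t)$, where
\[
\Omega(x)=\frac2\pi\Big(x\arcsin\frac x2+\sqrt{4-x^2}\Big)\ \text{ for } |x|\le2,\qquad \Omega(x)=|x|\ \text{ for }|x|\ge 2.
\]
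The random variables studied in this paper are
\[
D^{\pm}_{n,1}=\sup_{u\in\R}\pm\big(\omega_n(u)-\Omega_n(u)\big),\qquad
D^{\pm}_{n,2}=\max_{1\le k\le n}D^\pm_{k,1}.
\]
The first measures the error in the limit shape of the diagram, and the second that of the tableau.

\citet{LS} and \citet{VK77} proved that $D^\pm_{n,1}=o(\sqrt n)$ in probability when $\alpha=1$, and \citet{VK85} obtained the bound $O(n^{1/3})$. The question of the fluctuations around $\Omega$ goes back to \citet{LS}. \citet{K93} showed that they converge, as a generalized function, to a logarithmically correlated Gaussian process; see \citet{IO}. \citet{DF} extended the limit shape and Kerov's theorem to all $\alpha$. For $\alpha=1$, \citet{BS} proved that $\omega_n-\Omega_n$ is asymptotically normal at a fixed point of the bulk, with variance $\pi^{-2}\log n$. \citet{GH} proved rigidity of discrete $\beta$-ensembles up to arbitrarily small powers of the size. Recent work on related Jack measures, such as \citet{Xu}, concerns edge limits. These results do not determine the size of the supremum.

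Random matrix theory suggests an answer. \citet{FHK} predicted that the maximum of the log-characteristic polynomial of an $N\times N$ Haar unitary matrix is $\log N-\frac34\log\log N+O_\PP(1)$. The two terms were confirmed by \citet{ABB} and \citet{PZ18}. For the circular $\beta$-ensembles, \citet{CMN} proved tightness and \citet{PZ22} proved convergence in law. For Hermitian ensembles, the leading term for the eigenvalue counting function was found by \citet{CFLW} and \citet{BLZ}. The model result in two dimensions is the tightness theorem of \citet{BZ} for the Gaussian free field. We prove the corresponding statements, with both terms and a tight remainder, for Jack diagrams and tableaux.

In using the growth process we follow \citet{CRT}, who built on \citet{FG} to approximate the sum of the contents of $\lambda(n)$ by a normal variable. They decompose the sum along Kerov's process and zero-bias a step of the process. The size of the coupling is controlled by the moments of that step, and the event that the step is atypical is paid for separately. We decompose the whole profile along the same process. Unlike the content sum, the profile is not a martingale, and its conditional variances are random. We restore both properties, up to bounded errors, by following its Cauchy transform along the characteristics of the Burgers equation. This equation appears in \citet{K99}, and \citet{HL} used its characteristics for Dyson Brownian motion. For the maximum of the approximating Gaussian field we rely on \citet{DRZ}.

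Throughout, $\alpha$ is fixed and $\F_k$ is generated by $\lambda(0),\dots,\lambda(k)$. The positive constants $C$ and $c$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $\alpha$ and may change from line to line. We write $|v|_\infty$ for the maximum norm of a vector.

\begin{thm}\label{T1}
Let $\alpha>0$. For either choice of sign, the sequence
\[
D^\pm_{n,1}-\frac1\pi\Big(\log n-\frac32\log\log n\Big),\qquad n\ge3,
\]
is tight.
\end{thm}

\begin{rem}
In the usual scaling, Theorem~\ref{T1} gives the rate in the limit shape theorem:
\[
\sup_{x\in\R}\Big|\frac{\omega_n(x\sqrt n)}{\sqrt n}-\Omega(x)\Big|=\frac{\log n-\frac32\log\log n+O_\PP(1)}{\pi\sqrt n}.
\]
\end{rem}

Our comparison inequality allows different coordinates to be observed at different times. The same proof therefore treats the whole tableau.

\begin{thm}\label{T2}
Let $\alpha>0$. For either choice of sign, the sequence
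\[
D^\pm_{n,2}-\frac{\sqrt2}\pi\Big(\log n-\frac34\log\log n\Big),\qquad n\ge3,
\]
is tight.
\end{thm}

\begin{rem}
For each of these centered sequences, the proof bounds the upper limit of the probability of exceeding $x$ by $Ce^{-\pi x/2}$. We do not prove convergence in law, and our bounds are not uniform in $\alpha$.
\end{rem}

\section{A comparison inequality for zero-bias couplings}

Let $\zeta$ be a centered random vector, bounded or Gaussian. Let $\zeta'$ be an independent copy, and let $U$ be independent and uniform on $[0,1]$. Put $T=\zeta-\zeta'$ and $\zeta^*=\zeta'+UT$. For smooth $f$ whose derivatives grow at most exponentially,
\[
\E\langle\zeta,\nabla f(\zeta)\rangle=\tfrac12\E\langle T,\nabla f(\zeta)-\nabla f(\zeta')\rangle=\tfrac12\E\,\nabla^2f(\zeta^*)[T,T].
\]
In dimension one, this says that $\zeta^*$ has the $\zeta$-zero biased distribution once the probability is weighted by $T^2/\E T^2$; see \citet{GR}. Applying the identity to $f(y\,\cdot)$ and integrating in $y$ gives
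\begin{equation}\label{zb}
\E f(\zeta)-f(0)=\frac12\int_0^1y\,\E\,\nabla^2f(y\zeta^*)[T,T]\dd y .
\end{equation}
We apply \eqref{zb} to martingale steps, conditionally on the past. The first consequence is a standard inequality of the type proved by \citet{Fr}. It plays the role that the Rosenthal-type inequality has in \citet{CRT}.

\begin{prop}\label{Pexp}
Let $(M_k)_{k\le n}$ be a real martingale with $M_0=0$. Suppose that its increments are bounded by $B$, and that their conditional variances add up to at most $V$. Then, for $\kappa,x>0$,
\[
\E e^{\kappa M_n}\le \exp\big(\tfrac12\kappa^2Ve^{\kappa B}\big),\qquad
\PP\big(\max_k M_k\ge x\big)\le \exp\big(-\kappa x+\tfrac12\kappa^2Ve^{\kappa B}\big).
\]
\end{prop}

\begin{proof}
If $|\zeta|\le B$, then $|\zeta^*|\le B$, and \eqref{zb} gives $\E e^{\kappa\zeta}\le1+\frac12\kappa^2e^{\kappa B}\E\zeta^2$. Hence $\exp(\kappa M_k-\frac12\kappa^2e^{\kappa B}\langle M\rangle_k)$ is a supermartingale, and both bounds follow.
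\end{proof}

For a finite set $J$ and $x\in\R^J$, let
\[
\Psi_\beta(x)=\frac1\beta\log\sum_{l\in J}e^{\beta x_l}\ \ge\ \max_l x_l .
\]
The use of $\Psi_\beta$ in replacement arguments is due to \citet{Ch}. In the next proposition, each coordinate pays for its own errors through a random shift. There is then no additive error and no loss in $|J|$.

\begin{prop}\label{Pcomp}
There is an absolute constant $K$ with the following property. Let $\zeta_1,\dots,\zeta_n$ be martingale differences in $\R^J$ with $|\zeta_j|_\infty\le1$, and let $\Sigma_j$ be the covariance matrix of $\zeta_{j+1}$ given $\F_j$. Let $\gamma_1,\dots,\gamma_n$ be independent centered Gaussian vectors, where $\gamma_{j+1}$ has covariance matrix $\bar\Sigma_j$ and $\bar\Sigma_j(l,l)\le1/\log(2|J|)$. Suppose that $\F_j$-measurable variables $e_{j,l}\in[0,1/K]$ satisfy
\[
|\Sigma_j(l,l')-\bar\Sigma_j(l,l')|\le e_{j,l}+e_{j,l'},\qquad
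\E\big[|\zeta_{j+1,l}|^3\,\big|\,\F_j\big]+\bar\Sigma_j(l,l)^{3/2}\le e_{j,l}.
\]
Put $M=\sum_j\zeta_j$, $\Gamma=\sum_j\gamma_j$ and $R_l=K\sum_je_{j,l}$. If $0<\beta\le16$, $g'>0$ and $|g''|,|g'''|\le g'$, then
\[
\E g\big(\Psi_\beta(M-R)\big)\le\E g\big(\Psi_\beta(\Gamma)\big)\le\E g\big(\Psi_\beta(M+R)\big).
\]
\end{prop}

\begin{proof}
Constants in this proof are absolute. Let $\psi=g\circ\Psi_\beta$. The first three derivatives of $\Psi_\beta$ at $x$ are the mean, $\beta$ times the covariance, and $\beta^2$ times the third cumulant under the probability weights $e^{\beta(x_l-\Psi_\beta(x))}$. Hence $\partial_l\psi>0$ and
\begin{gather}
\sum_{l'}|\partial_l\partial_{l'}\psi|\le C\partial_l\psi,\qquad
\big|\nabla^3\psi[v,v',v']\big|\le C\sum_l\big(|v_l|^3+|v_l'|^3\big)\partial_l\psi,\notag\\
\partial_l\psi(x+v)\le e^{33|v|_\infty}\partial_l\psi(x).\label{harn}
\end{gather}
Apply \eqref{zb} to $f=\psi(x+\cdot)$, and replace $\nabla^2\psi(x+y\zeta^*)$ by $\nabla^2\psi(x)$. This shows that $\E\psi(x+\zeta)$ differs from $\psi(x)+\frac12\langle\operatorname{Cov}\zeta,\nabla^2\psi(x)\rangle$ by at most
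\[
C\sum_l\partial_l\psi(x)\,\E\Big[|\zeta_l|^3e^{33(|\zeta|_\infty+|\zeta'|_\infty)}\Big].
\]
We use this for $\zeta_{j+1}$ given $\F_j$, and for $\gamma_{j+1}$. A union bound gives $\PP(|\gamma_{j+1}|_\infty>y)\le2^{1-y^2/2}$ for $y\ge2$. So in the Gaussian case, the last expectation is at most $C\bar\Sigma_j(l,l)^{3/2}$ by the Cauchy--Schwarz inequality. Therefore
\[
\big|\E[\psi(x+\zeta_{j+1})\mid\F_j]-\E\psi(x+\gamma_{j+1})\big|\le C_1\sum_le_{j,l}\,\partial_l\psi(x).
\]
Let $e_j=(e_{j,l})_l$. By \eqref{harn}, adding $Ke_j$ to $x+\zeta_{j+1}$ increases $\psi$ by at least $e^{-66}K\sum_le_{j,l}\partial_l\psi(x)$, and subtracting $Ke_j$ decreases it by at least as much. With $K=e^{66}C_1$, we obtain
\[
\E[\psi(x+\zeta_{j+1}-Ke_j)\mid\F_j]\le\E\psi(x+\gamma_{j+1})\le\E[\psi(x+\zeta_{j+1}+Ke_j)\mid\F_j].
\]
Take the $\gamma_j$ independent of the martingale. Apply these inequalities at the points $x=\sum_{i<j}(\zeta_{i+1}\mp Ke_i)+\sum_{i>j}\gamma_{i+1}$ and sum over $j$.
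\end{proof}

\section{Local bounds for Kerov's growth process}\label{S3}

In this section we approximate one value of the profile by a martingale. Put
\[
h_k(u)=\tfrac12(\omega_k(u)-|u|),\qquad \bar h_t(u)=\tfrac12(\Omega_t(u)-|u|),\qquad\Delta_k=h_k-\bar h_k .
\]
Both $h_k$ and $\bar h_k$ are nonnegative and $1$-Lipschitz, with integral $k$. For $\im z>0$, let $H_k(z)=\int h_k(v)(z-v)^{-1}\dd v$, define $\bar H_t$ in the same way from $\bar h_t$, and put $F_k=H_k-\bar H_k$.

Let $x_{k+1}$ be the local minimum chosen at step $k+1$, and let $\mu_k$ be its law given $\F_k$. The Cauchy transform of $\mu_k$ is $G_k=G_{\lambda(k)}$. Let $\bar\mu_t$ be the semicircle law of variance $t$. Its Cauchy transform $\bar G_t$ satisfies
\begin{equation}\label{sc}
\bar G_t(w+t/w)=\frac1w,\qquad \bar G_t'(w+t/w)=-\frac1{w^2-t}\qquad(\im w>0,\ |w|^2>t).
\end{equation}
The measure $h_k''$ has unit masses at the local minima, masses $-1$ at the local maxima, and a further mass $-1$ at $0$. Also, $\partial_t\bar h_t$ is the density of $\bar\mu_t$, and $\partial_t\log\bar G_t=-\bar G_t'$. It follows that
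\begin{equation}\label{GH}
\log G_k=-\log z-H_k',\qquad \log\bar G_t=-\log z-\bar H_t',\qquad\partial_t\bar H_t=\bar G_t .
\end{equation}
In particular, $\xi_k:=\log G_k-\log\bar G_k=-F_k'$. With $\nu_k=(1-\omega_k')/2\in[0,1]$, we have
\begin{equation}\label{pois}
-\im\log G_k(u+i\eta)=\int\frac{\eta\,\nu_k(v)}{(v-u)^2+\eta^2}\dd v ,
\end{equation}
and likewise for $\bar G_t$ and $\bar\nu_t=(1-\Omega_t')/2$. Hence, at height $\eta$,
\begin{equation}\label{apriori}
|(\log G_k)'|\le\frac{-\im\log G_k}{\eta}\le\frac\pi\eta,\qquad|(\log G_k)''|\le\frac C{\eta^2},\qquad |H_k''|\le \frac C\eta,
\end{equation}
and the same holds for the barred functions. Finally, adding a box increases $h_k$ by a translate of the density of $aU_1-bU_2$, where $U_1,U_2$ are independent and uniform on $[0,1]$. If $\phi$ is the Cauchy transform of this density, then
\begin{equation}\label{step}
H_{k+1}(z)-H_k(z)=\phi(z-x_{k+1}).
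\end{equation}

Let $L_0\ge8(a+b)$ be a large power of $2$, depending only on $\alpha$. It will be chosen in Proposition~\ref{Ploc}, and until then constants do not depend on it. A \emph{level} is a number of the form $L=2^iL_0$ with $i\ge0$. A \emph{site} is a pair $(n,\theta)$, with $n$ a positive integer and $0<\theta\le\pi/2$, such that
\[
N:=\sqrt n\,s^3\ge L_0,\qquad\text{where } s=\sin\theta.
\]
It represents the point $2\sqrt n\cos\theta$ at time $n$. We fix a site for the rest of this section. All bounds are uniform over sites.

For $r>\sqrt n$ and $0\le j\le n$, put $w=re^{i\theta}$ and
\[
z_j=w+\frac jw,\qquad\eta_j=\im z_j=\frac{s(r^2-j)}r,\qquad\Lambda_j=s\eta_j,\qquad\delta_j=\frac1{r^2-j}.
\]
We display the argument $r$ when needed. The path $j\mapsto z_j$ is a characteristic: $\bar G_j(z_j)=1/w$ for all $j$. We have $\Lambda_{j+1}=(1-\delta_j)\Lambda_j$ and $s^2\le\partial_r\Lambda_j\le2s^2$. When $\Lambda_k\ge1$ and $j\le k$,
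\begin{equation}\label{basic}
\frac sr=\eta_j\delta_j,\qquad\frac1r\le\frac s{\eta_j},\qquad\frac1{r^2}\le\delta_j\le\frac1{\eta_j^2},\qquad
\sum_{j<k}\delta_j\Lambda_j^{-p}\le\frac{\Lambda_k^{-p}}p\quad(p>0).
\end{equation}
Since $|w^2-j|^2=(r^2-j)^2+4jr^2s^2$, we also have
\begin{equation}\label{Pj}
|w^2-j|\asymp(r^2-j)P_j,\qquad P_j:=1+\frac{rs^3}{\Lambda_j},\qquad
|\partial_rz_j|=\frac{|w^2-j|}{r^2}\le Cs\Big(1+\frac{\Lambda_j}N\Big).
\end{equation}

Define $r_0$ by $\Lambda_n(r_0)=L_0$. For a level $L$, let $\A_k(L)\in\F_k$ be the event that
\begin{equation}\label{Adef}
\eta_j|\xi_j(z_j)|\le\tfrac12\max\{L,\Lambda_j^{1/4}\}\quad\text{for all }j\le k\text{ and }r\ge r_0\text{ with }\Lambda_j(r)\ge L .
\end{equation}
These events increase with $L$, and $\A_0(L)$ is certain because $\xi_0=0$. Since $|F_j'(z_j)|\le2n/\eta_j^2$, the event $\A_n(L)$ is certain when $L\ge2\sqrt n$. Let $\Xi$ be the smallest level $L$ for which $\A_n(L)$ holds.

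If $L^6\le N$, let $t(L)$ be the last $j$ with $\Lambda_j(r_0)\ge L^6$. It exists because $\Lambda_0(r_0)\ge N$, and it satisfies $\Lambda_{t(L)}(r_0)\le2L^6$. If $L^6>N$, put $t(L)=0$. In both cases $t(L)<n$.

The event \eqref{Adef} involves only one ray in the $w$-plane. The next lemma shows that this is enough to control derivatives.

\begin{lem}\label{Lray}
Suppose that $\A_j(L)$ holds, $r\ge r_0$ and $\Lambda_j\ge L$. Put $\eps_j=(L/\Lambda_j)^{3/8}$ and $f=G_j-\bar G_j$. Then
\begin{gather}
|\xi_j(z_j)|\le\tfrac12s\eps_j^2,\qquad|f(z_j)|\le\eps_j^2\eta_j\delta_j,\qquad\int\frac{\mu_j(\mathrm dx)}{|z_j-x|^2}\le2\delta_j,\label{r1}\\
|f'(z)|\le C\eps_j\delta_j\quad\text{whenever }|z-z_j|\le\eps_j\eta_j/2,\label{r2}\\
Q_j:=\int\frac{\eta_j^2\,\mu_j(\mathrm dx)}{|z_j-x|^4}\le C\delta_j\Big(\min\{1,rs^3/\Lambda_j\}^2+\eps_j\Big).\label{r3}
\end{gather}
\end{lem}

\begin{proof}
The first bound follows from \eqref{Adef}, and the second from $f(z_j)=(e^{\xi_j(z_j)}-1)/w$. The integral in \eqref{r1} equals $-\im G_j(z_j)/\eta_j$, and its analogue for $\bar\mu_j$ equals $\delta_j$. This proves \eqref{r1}, which in turn gives $|f''|\le C\delta_j/\eta_j$ on the disc $|z-z_j|\le\eta_j/2$.

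Choose $r'>r$ such that $z'=z_j(r')$ is at distance $\eps_j\eta_j/2$ from $z_j$. Since $\Lambda_j(r')\ge\Lambda_j(r)$, we have $|f(z')|\le s\eps_j^2/r'\le\eps_j^2\eta_j\delta_j$. Taylor's formula between $z_j$ and $z'$ gives $|f'(z_j)|\le C\eps_j\delta_j$. The bound on $f''$ extends this to \eqref{r2}.

Finally, $2Q_j=-\im G_j(z_j)/\eta_j+\re G_j'(z_j)$. By \eqref{sc}, \eqref{r1} and \eqref{r2},
\[
Q_j=\frac12\Big(\delta_j-\re\frac1{w^2-j}\Big)+O(\eps_j\delta_j)=\frac{r^2s^2(r^2+j)\,\delta_j}{|w^2-j|^2}+O(\eps_j\delta_j).
\]
Now \eqref{r3} follows from \eqref{Pj}.
\end{proof}

The following proposition shows that $\Xi$ has a very light tail, even after conditioning on everything that happened at coarser scales.

\begin{prop}\label{Ploc}
If $L_0$ is large enough, then for every level $L\ge2L_0$,
\[
\PP(\Xi=L\mid\F_{t(L)})\le Ce^{-cL^2}.
\]
\end{prop}

\begin{proof}
Put $t=t(L)$ and $L'=L/2$, and let $\eps_j$ refer to the level $L'$. On $\{\Xi=L\}$ there is a first time $k$ at which $\A_k(L')$ fails, and a radius $r$ at which it fails. The bounds in \eqref{Adef} for $L$ and $L'$ agree when $\Lambda_j\ge L^4$. Hence
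\begin{equation}\label{fail}
L'\le\Lambda_k(r)<L^4,\qquad k>t,\qquad r_0\le r\le r_0+L^4/s^2,\qquad\eta_k|\xi_k(z_k)|>L/4 .
\end{equation}

We first study a fixed radius $r\in[r_0,r_0+(L^4+1)/s^2]$ and a time $k\in(t,n]$ with $L'\le\Lambda_k\le L^4+1$. Write $\xi_j$ for $\xi_j(z_j)$. For $t\le j<k$, \eqref{GH}, \eqref{apriori} and \eqref{step} give
\[
\xi_{j+1}-\xi_j=e^{-\xi_j}G_j'(z_j)-\phi'(z_{j+1}-x_{j+1})+O(\delta_j/\eta_j^2).
\]
Since $\eta_j\ge L_0$, we have $-\phi'(z_{j+1}-x)=(z_j-x)^{-2}+O(|z_j-x|^{-3})$ for real $x$. On $\A_j(L')$, the conditional mean of $-\phi'(z_{j+1}-x_{j+1})$ is therefore $-G_j'(z_j)+O(\sqrt{\delta_jQ_j}/\eta_j)$. Let $\chi_{j+1}$ be this variable, centered and multiplied by $\one(\A_j(L'))$. Then $|\chi_{j+1}|\le C/\eta_j^2$, and its conditional second moment is at most $CQ_j/\eta_j^2$. On $\A_j(L')$, \eqref{sc} and Lemma~\ref{Lray} yield
\[
\xi_{j+1}=\Big(1+\frac1{w^2-j}\Big)\xi_j+\chi_{j+1}+O\Big(\delta_j\eps_j|\xi_j|+\frac{\sqrt{\delta_jQ_j}}{\eta_j}+\frac{\delta_j}{\eta_j^2}\Big).
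\]
Multiply by $A_{j+1}$, where $A_j=(s/r)(w^2-j)$, so that $|A_j|\asymp\eta_jP_j$. Since $\delta_j\le\eps_j$, we get
\begin{equation}\label{rec}
A_{j+1}\xi_{j+1}-A_j\xi_j=A_{j+1}\chi_{j+1}+O\big(\delta_j\eps_j|A_j\xi_j|+P_j\sqrt{\delta_jQ_j}+P_j\delta_j/\eta_j\big).
\end{equation}
By \eqref{r3}, and because $P_j$ increases with $j$,
\begin{equation}\label{PQ}
P_j^2Q_j\le C\delta_j\big((rs^3/\Lambda_j)^2+P_j^2\eps_j\big)\le CP_k^2\,\delta_j(\Lambda_k/\Lambda_j)^{3/8}.
\end{equation}
By \eqref{basic}, the last two terms in \eqref{rec} add up to at most $CP_k$, and $\sum_{j<k}\delta_j\eps_j\le C$.

The initial value is also small. It vanishes if $t=0$. If $t>0$, then $L^6\le\Lambda_t\le CL^6\le Crs^3$. Thus $P_t\le CP_k\Lambda_k/\Lambda_t$, and on $\A_t(L')$,
\[
|A_t\xi_t|\le CP_t\Lambda_t^{1/4}\le CP_k\Lambda_k\Lambda_t^{-3/4}\le CP_k .
\]
Put $S_i=\sum_{t\le j<i}A_{j+1}\chi_{j+1}$. Gronwall's inequality applied to \eqref{rec} shows that, on $\A_{k-1}(L')$,
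\begin{equation}\label{gron}
\eta_k|\xi_k|\le C_2\Big(1+P_k^{-1}\max_{t\le i\le k}|S_i|\Big).
\end{equation}

Up to time $k$, the martingale $S/P_k$ has increments at most $C/L$. By \eqref{PQ}, its conditional variances add up to at most $C$. Let $c_0=1/(32C_2)$. Apply Proposition~\ref{Pexp} to the real and imaginary parts, with $\kappa$ a small multiple of $L$. This gives
\[
\PP\Big(\max_{t\le i\le k}|S_i|>\tfrac12c_0LP_k\ \Big|\ \F_t\Big)\le Ce^{-cL^2}.
\]
We use this bound for the $O(L^9)$ radii in $r_0+s^{-2}L^{-5}\mathbb Z$ that lie in our range. For each radius, we use it at the last admissible time $k$ in each of the $O(\log L)$ dyadic ranges of $\Lambda_k$. Within such a range, $P_k$ changes by a factor at most $2$. So there is an event of conditional probability at least $1-Ce^{-cL^2}$ on which $\max_{i\le k}|S_i|\le c_0LP_k$ for all these radii and all admissible $k$.

It remains to exclude \eqref{fail} on this event. Given $k$ and $r$ as in \eqref{fail}, let $r'\in[r,r+s^{-2}L^{-5}]$ be one of the chosen radii. Put $z'=z_k(r')$ and $\eta'=\im z'\ge L/(2s)$. If $L_0$ is large, \eqref{gron} gives $\eta'|\xi_k(z')|\le L/16$. In particular, the positive harmonic functions $-\im\log G_k$ and $-\im\log\bar G_k$ are at most $Cs$ at $z'$. By Harnack's inequality and \eqref{apriori}, $|\xi_k'|\le Cs/\eta'$ on the disc $|z-z'|\le\eta'/2$. By \eqref{Pj}, $|z_k(r)-z'|\le C/(sL)$, so $z_k(r)$ lies in this disc. Therefore
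\[
\eta_k(r)\,|\xi_k(z_k(r))|\le L/16+C/L<L/4
\]
if $L_0$ is large. This contradicts \eqref{fail}.
\end{proof}

From now on $L_0$ is fixed, and constants may depend on it. Define
\[
\zeta_{j+1}(r)=\E[\im\phi(z_{j+1}-x_{j+1})\mid\F_j]-\im\phi(z_{j+1}-x_{j+1}),\qquad
M_k(r,L)=\sum_{j<k}\one(\A_j(L))\,\zeta_{j+1}(r).
\]
For $r\ge r_0$ we have $|\zeta_{j+1}|\le2/\eta_{j+1}\le1$. Moreover, $|\im\phi(z_{j+1}-x)|\le C\eta_j|z_j-x|^{-2}$. So under the assumptions of Lemma~\ref{Lray},
\begin{equation}\label{mom}
\E[\zeta_{j+1}^2\mid\F_j]\le CQ_j,\qquad\E[|\zeta_{j+1}|^3\mid\F_j]\le C\delta_j/\eta_j .
\end{equation}

\begin{lem}\label{Lmart}
If $\A_k(L)$ holds, $r\ge r_0$ and $\Lambda_k(r)\ge L$, then $|\im F_k(z_k)+M_k(r,L)|\le CL$.
\end{lem}

\begin{proof}
Again write $\xi_j=\xi_j(z_j)$. By \eqref{apriori} and \eqref{step},
\[
H_{j+1}(z_{j+1})-H_j(z_j)=\phi(z_{j+1}-x_{j+1})+H_j'(z_j)/w+O(\delta_j/\eta_j).
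\]
By \eqref{GH}, the derivative of $y\mapsto\bar H_y(w+y/w)$ is $(1+\log w-\log(w+y/w))/w$. Hence
\[
\bar H_{j+1}(z_{j+1})-\bar H_j(z_j)=\big(1+\bar H_j'(z_j)\big)/w+O(\delta_j/\eta_j).
\]
Next,
\[
\phi(z_{j+1}-x)=\frac1{z_j-x}+\frac{(a-b)/2-1/w}{(z_j-x)^2}+O(|z_j-x|^{-3}).
\]
Recall that $G_j(z_j)=e^{\xi_j}/w$ and $H_j'(z_j)-\bar H_j'(z_j)=-\xi_j$. By Lemma~\ref{Lray}, the conditional mean of $F_{j+1}(z_{j+1})-F_j(z_j)$ is
\[
\frac{e^{\xi_j}-1-\xi_j}w+\frac{a-b}{2(w^2-j)}+O(\delta_j\eps_j).
\]
The first term is $O(s^2\eps_j^4/r)=O(\delta_jL^{3/2}\Lambda_j^{-1/2})$, which sums to $O(L)$ by \eqref{basic}. The sum of $(w^2-j)^{-1}$ over $j<k$ is $-\log(1-k/w^2)+O(1)$, which has bounded imaginary part. The remaining errors sum to $O(1)$. Since $F_0=0$, the lemma follows.
\end{proof}

We attach the following variables to the site:
\begin{gather*}
Y=\pi\Delta_n(2\sqrt n\cos\theta),\qquad X_k=M_k(r_0,L_0),\qquad\tau=\min\big(\{j:\A_j(L_0)\text{ fails}\}\cup\{n\}\big),\\
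\Theta=|Y-X_{t(\Xi)}|+|X_n-X_{t(\Xi)}|+\Xi .
\end{gather*}
Thus $X_k=\sum_{j<k\wedge\tau}\zeta_{j+1}(r_0)$. We also put $v_j=\delta_j\min\{1,N/\Lambda_j\}$.

\begin{prop}\label{Psite}
We have $\tau>t(\Xi)$. For every level $L$, $\sum_{t(L)\le j<n}v_j(r_0)\le C\log L$. If $L\le N$, then
\[
\E\big[e^{24\Theta}\,\one(\Xi=L)\ \big|\ \F_{t(L)}\big]\le Ce^{-cL^2}.
\]
\end{prop}

\begin{proof}
Let $t=t(L)$. If $t>0$, then $\Lambda_j(r)\ge L^6$ for all $j\le t$ and $r\ge r_0$, and there the bounds in \eqref{Adef} for $L$ and $L_0$ agree. Hence $\A_n(L)\subset\A_t(L_0)$, which is also true if $t=0$. This proves the first claim.

Comparison with an integral gives
\[
\sum_{t\le j<n}v_j\le\int_1^{\Lambda_t}\min\{1,N/y\}\frac{\mathrm dy}y\le1+\log\min\{\Lambda_t,N\}.
\]
At $r_0$ the minimum is at most $2L^6$, which proves the second claim.

Now let $L\le N$, and define $r_L$ by $\Lambda_n(r_L)=L$. Then $r_L\le2\sqrt n$ and $r_L-r_0\le L/s^2$. So the sum above is at most $C\log L$ at $r_L$ as well. By \eqref{r3}, \eqref{mom} and Proposition~\ref{Pexp}, the variable
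\[
W=|M_n(r_L,L)-M_t(r_L,L)|+|X_n-X_t|
\]
satisfies $\E[e^{48W}\mid\F_t]\le L^C$.

Suppose that $\Xi=L$. At $r=r_L$,
\[
0\le\re z_n-2\sqrt n\cos\theta\le\frac{(r^2-n)^2}{r^3}=\eta_n\frac L{rs^3}\le\eta_n .
\]
Lemma~\ref{LA1} in the Appendix and Lemma~\ref{Lmart} therefore give
\[
Y=-\im F_n(z_n(r_L))+O(L)=M_n(r_L,L)+O(L).
\]
We claim that $M_t(r_L,L)=X_t+O(L)$. This is trivial if $t=0$. Otherwise $\Lambda_t\le CN$ for $r\in[r_0,r_L]$. On this interval, $|\partial_rz_t|\le Cs$ by \eqref{Pj}, and $|F_t'(z_t)|\le s$ by \eqref{r1}. Hence $|F_t(z_t(r_L))-F_t(z_t(r_0))|\le CL$. The claim follows from Lemma~\ref{Lmart}, applied at $(r_L,L)$ and at $(r_0,L_0)$.

Thus $\Theta\le CL+W$ on $\{\Xi=L\}$. By the Cauchy--Schwarz inequality and Proposition~\ref{Ploc}, the conditional expectation is at most $Ce^{CL}L^Ce^{-cL^2}$. This gives the stated bound after a change of constants. For $L=L_0$, Proposition~\ref{Ploc} is not needed.
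\end{proof}

\section{Proofs of the main results}

We prove both theorems together, taking $d=1$ for Theorem~\ref{T1} and $d=2$ for Theorem~\ref{T2}. From now on $n$ is the large integer appearing in these theorems. Put
\[
m_N=\sqrt d\,\log N-\frac3{4\sqrt d}\log\log N .
\]
Since $\omega_k-\Omega_k=2\Delta_k$, we must show that the supremum of $\pm\pi\Delta_k(u)$ is $m_{\sqrt n}+O_\PP(1)$. Here $k=n$ if $d=1$, and $k$ ranges over $1,\dots,n$ if $d=2$.

Take integers $n'\le n$ and $n^*\in[n'/3,n']$, and an angle $\vartheta\in(0,\pi/2]$ such that
\begin{equation}\label{adm}
N:=\lfloor\sqrt{n'}\,\vartheta^3\rfloor\ge(\log n)^{3/4}.
\end{equation}
The \emph{grid} with these parameters consists of the sites $(n_l,\theta_l)$, $l\in\{0,\dots,N-1\}^d$, where
\[
\theta_l=\vartheta\Big(1-\frac{3l_1}{4(N-1)}\Big),\qquad n_l=n^*-l_2\varsigma,\qquad\varsigma=\Big\lfloor\frac{\vartheta n'}{20N}\Big\rfloor,
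\]
and $l_2=0$ if $d=1$. Then $\theta_l\in[\vartheta/4,\vartheta]$ and $n_l\in[n'/4,n']$. The objects of Section~\ref{S3} now carry the index $l$, and are evaluated at the radius $r_0$ and the level $L_0$ of that site. We have
\[
N_l\asymp N,\qquad |w_l|\asymp\sqrt{n'},\qquad |w_l|^2-n_l\asymp n'\vartheta/N,\qquad\delta_j^l\le C/N .
\]

For $j<n_l\wedge n_{l'}$, let $\Sigma_j(l,l')$ be the covariance of $\zeta^l_{j+1}$ and $\zeta^{l'}_{j+1}$ given $\F_j$. Let $\bar\Sigma_j(l,l')$ be the covariance of $\im(z_j^l-x)^{-1}$ and $\im(z^{l'}_j-x)^{-1}$ when $x$ has law $\bar\mu_j$. For other $j$, put $\bar\Sigma_j(l,l')=0$. Each $\bar\Sigma_j$ is a covariance matrix.

\begin{lem}\label{Lcov}
For $j<n_l\wedge n_{l'}$, we have $|\bar\Sigma_j(l,l')|\le Cv_j^l$. For $j<\tau_l\wedge\tau_{l'}$,
\begin{equation}\label{cov2}
|\Sigma_j(l,l')-\bar\Sigma_j(l,l')|\le C\big(\delta_j^l\eps_j^l+\delta_j^{l'}\eps_j^{l'}\big).
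\end{equation}
Moreover,
\begin{equation}\label{cov3}
\sum_j\bar\Sigma_j(l,l')=\frac12\log\frac N{1+|l-l'|}+O(1).
\end{equation}
\end{lem}

\begin{proof}
We drop the indices $j$ and $l$, and mark the objects belonging to $l'$ with a prime. If $x$ has Cauchy transform $G$, then the bilinear covariance of $(z-x)^{-1}$ and $(z'-x)^{-1}$ is
\begin{equation}\label{cc}
-\frac{G(z)-G(z')}{z-z'}-G(z)G(z').
\end{equation}
The covariance of the imaginary parts is half the real part of the difference between \eqref{cc} at $(z,\bar z')$ and at $(z,z')$. For $\bar\mu_j$, \eqref{sc} gives
\begin{equation}\label{barS}
\bar\Sigma_j(l,l')=\frac12\re\Big[\frac1{w\bar w'-j}-\frac1{ww'-j}-\frac1{w\bar w'}+\frac1{ww'}\Big].
\end{equation}
Since $r\asymp r'$, all four denominators have modulus at least $rr'-j\ge c/\delta$. Hence \eqref{barS} is $O(\delta)$. Taking the terms in pairs and using $|w'-\bar w'|\le2r'\vartheta$, we see that it is also $O(r^2\vartheta\delta^2)=O(\delta N/\Lambda)$. This proves the first claim.

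For \eqref{cov2}, we first replace $\phi(z_{j+1}-x)$ by $(z_j-x)^{-1}$ at both sites. By Young's inequality and \eqref{r1}, this changes the covariance by at most
\[
C\int\big(|z-x|^{-3}+|z'-x|^{-3}\big)\mu_j(\mathrm dx)\le C(\delta/\eta+\delta'/\eta').
\]
It remains to compare \eqref{cc} for $G_j$ and $\bar G_j$. By \eqref{r1} and $\eta,\eta'\le C\min\{r,r'\}$, the products differ by $O(\eps^2\delta+\eps'^2\delta')$. The divided difference of $f=G_j-\bar G_j$ is $O(\eps\delta+\eps'\delta')$. Indeed, this follows from \eqref{r1} when the two points are at distance at least $\max\{\eps\eta,\eps'\eta'\}/2$, which is always so for $z$ and $\bar z'$. Otherwise it follows from \eqref{r2}.

Finally, let $k=n_l\wedge n_{l'}$. Summing \eqref{barS} over $j<k$ gives
\[
\frac12\log\frac{|ww'-k|}{|w\bar w'-k|}+O(1).
\]
Here $rr'-k\asymp|n_l-n_{l'}|+n'\vartheta/N$. Therefore
\[
|w\bar w'-k|\asymp(rr'-k)+n'|\theta_l-\theta_{l'}|\asymp n'\vartheta\,\frac{1+|l-l'|}N,\qquad|ww'-k|\asymp n'\vartheta .
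\]
This proves \eqref{cov3}.
\end{proof}

Let $\mathcal G$ be the event that $\Xi_l\le N_l$ at all sites of the grid. By Proposition~\ref{Ploc} and \eqref{adm},
\begin{equation}\label{G}
\PP(\mathcal G^c)\le CN^2e^{-cN^2}\le Ce^{-c(\log n)^{3/2}}.
\end{equation}
We write $Y=(Y_l)_l$ and $\Theta=(\Theta_l)_l$.

\begin{prop}\label{Pgrid}
For either sign, uniformly over grids, the following statements hold.

{\rm(i)} For large $n$, $\E\big[\one(\mathcal G)\exp\Psi_8(\pm Y+2\Theta)\big]\le Ce^{m_N}$.

{\rm(ii)} $\lim_{x\to\infty}\limsup_{n\to\infty}\PP\big(\max_l\pm Y_l\le m_N-x\big)=0$.
\end{prop}

\begin{proof}
We treat the plus sign. For the minus sign, change the signs of all the martingales.

Let $\Gamma$ be the centered Gaussian vector with covariance matrix $\sum_j\bar\Sigma_j$. For stopping times $\sigma_l\le\tau_l$, consider the martingale whose $l$-th coordinate is $X^l$ stopped at $\sigma_l$. By Lemma~\ref{Lcov} and \eqref{mom}, Proposition~\ref{Pcomp} applies to it with
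\[
e_{j,l}=C\,\one(j<n_l)\big(\delta_j^l\eps^l_j+v_j^l\,\one(j\ge\sigma_l)\big).
\]
Its smallness conditions hold for large $n$ because $\delta_j^l\le C/N$. By \eqref{basic} and Proposition~\ref{Psite}, the resulting shifts satisfy, for every level $L$,
\begin{equation}\label{Rl}
R_l\le C\log L\qquad\text{on }\{\sigma_l\ge t_l(L)\}.
\end{equation}

To prove (i), fix a level $L$, and write $t_l=t_l(L)$ and $W_l=\exp(8X^l_{t_l})\one(\tau_l>t_l)$. Take $\sigma_l=\tau_l\wedge t_l$, $\beta=8$ and $g(y)=e^y$ in Proposition~\ref{Pcomp}. By \eqref{Rl}, \eqref{cov3} and Lemma~\ref{LA3},
\begin{equation}\label{Wsum}
\E\Big(\sum_lW_l\Big)^{1/8}\le L^C\,\E e^{\Psi_8(\Gamma)}\le CL^Ce^{m_N}.
\end{equation}
On $\{\Xi_l=L\}$ we have $\tau_l>t_l$ and $Y_l+2\Theta_l\le X^l_{t_l}+3\Theta_l$. So the variables
\[
Z_l(L)=e^{8(Y_l+2\Theta_l)}\one(\Xi_l=L\le N_l)
\]
satisfy $\E[Z_l(L)\mid\F_{t_l}]\le Ce^{-cL^2}W_l$, by Proposition~\ref{Psite}. The subadditivity of $y\mapsto y^{1/8}$, Lemma~\ref{LA2} and \eqref{Wsum} now give
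\[
\E\big[\one(\mathcal G)e^{\Psi_8(Y+2\Theta)}\big]\le\sum_L\E\Big(\sum_lZ_l(L)\Big)^{1/8}\le Ce^{m_N}\sum_LL^Ce^{-cL^2}\le Ce^{m_N}.
\]

To prove (ii), take $\sigma_l=\tau_l$, $\beta=16$ and $g(y)=-1/(1+e^{y-m_N+x})$. This function satisfies the conditions of Proposition~\ref{Pcomp}. With $X=(X^l_{n_l})_l$, we obtain
\[
\PP\big(\Psi_{16}(X+R)\le m_N-x\big)\le-2\,\E g(\Psi_{16}(\Gamma))\le2\,\PP\big(\max_l\Gamma_l\le m_N-x/2\big)+2e^{-x/2}.
\]
Since $\tau_l>t_l(\Xi_l)$, \eqref{Rl} gives $R_l\le C\log\Xi_l\le\Xi_l+C$. Hence $X^l_{n_l}+R_l\le Y_l+\Theta_l+C$. By Lemma~\ref{LA3}, it follows that $\Psi_{16}(Y+\Theta)\ge m_N-O_\PP(1)$. On the other hand, $\Psi_8(Y+2\Theta)\le m_N+O_\PP(1)$ by (i) and \eqref{G}. Finally,
\[
\sum_le^{16(Y_l+\Theta_l)}\le e^{8\max_lY_l}\sum_le^{8(Y_l+2\Theta_l)}.
\]
Therefore $\max_lY_l\ge2\Psi_{16}(Y+\Theta)-\Psi_8(Y+2\Theta)\ge m_N-O_\PP(1)$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{T1} and~\ref{T2}]
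The grid with $n'=n^*=n$ and $\vartheta=\pi/2$ has $N\asymp\sqrt n$. Proposition~\ref{Pgrid}(ii) for this grid gives both lower bounds.

For the upper bounds it is enough to consider $u\ge0$. Indeed, transposition reflects the profiles and turns the process with parameter $\alpha$ into the process with parameter $1/\alpha$.

We use the angles $\vartheta=2^{-i}\pi/2$, $i\ge0$, subject to \eqref{adm}. If $d=1$, we take $n'=n^*=n$. If $d=2$, we take $n'=\lceil2^{-i'}n\rceil$ for $i'\ge0$. For each pair $(n',\vartheta)$ we then put $\varsigma'=\lceil\sqrt{n'}/\vartheta\rceil$, and use all the values
\[
n^*=n'-p\varsigma'-qN\varsigma\ \ge n'/3,\qquad p,q\in\mathbb Z,\quad0\le p\le\varsigma/\varsigma',\quad q\ge0 .
\]
These are at most $C\vartheta^{-2}$ grids, and every integer in $[n'/2,n']$ lies between two of their times that are at most $\varsigma'$ apart.

There are at most $Cn$ grids in all. So by \eqref{G}, all the events $\mathcal G$ hold with probability $1-o(1)$. The derivative of $m_N$ with respect to $\log N$ is at least $3/4$ for large $N$. Hence a grid with indices $i,i'$ has $e^{m_N-m_{\sqrt n}}\le C2^{-9i/4-3i'/8}$, where $i'=0$ if $d=1$. Proposition~\ref{Pgrid}(i) and Markov's inequality give
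\begin{equation}\label{union}
\PP\big(|Y_l|\ge m_{\sqrt n}+x\text{ at some site}\big)\le Ce^{-x}\sum_{i,i'\ge0}4^i\,2^{-9i/4-3i'/8}+o(1)\le Ce^{-x}+o(1).
\end{equation}

We now pass from the sites to arbitrary points. For $u\ge0$, the functions $h_k(u)$ and $\bar h_k(u)$ are nondecreasing in $k$ and nonincreasing in $u$. At $u=2\sqrt t\cos\theta$,
\begin{equation}\label{der}
\partial_t\bar h_t(u)=\frac{\sin\theta}{\pi\sqrt t},\qquad\partial_u\bar h_t(u)=-\frac\theta\pi .
\end{equation}
Let $k\in[n'/2,n']$, with $k=n$ if $d=1$. Let $u=2\sqrt k\cos\theta$, where $\theta\in[\vartheta/3,2\vartheta/3]$, or $\theta\in[\vartheta/3,\vartheta]$ if $\vartheta=\pi/2$. Move from $k$ to the nearest grid time above it, keeping $u$ fixed. This changes the angle by $O(\vartheta/N)$, so the angle stays in $[\vartheta/4,\vartheta]$. Then decrease $u$, by at most $C/\vartheta$, until a site is reached. These two moves do not decrease $h$, and by \eqref{der} they change $\bar h$ by $O(1)$. Hence $\pi\Delta_k(u)\le Y_l+C$ at that site. Moving in the opposite directions gives a site with $\pi\Delta_k(u)\ge Y_{l'}-C$. So \eqref{union} controls all these points.

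Two regions remain. The first is the extreme edge. For a given $n'$, let $\vartheta_*$ be the smallest angle used, and put $u_*=2\sqrt k\cos(\vartheta_*/3)$. For $u\ge u_*$, monotonicity and \eqref{der} give
\[
|\Delta_k(u)|\le|\Delta_k(u_*)|+\bar h_k(u_*)\le|\Delta_k(u_*)|+C(\log n)^{3/4}.
\]
Over all $n'$, there are at most $Cn^{1/3}$ grids with angle $\vartheta_*$, and each has $e^{m_N}\le C(\log n)^2$. By Proposition~\ref{Pgrid}(i), with probability $1-o(1)$, all their sites satisfy $|Y_l|\le0.4\log n$. On this event, $\pi|\Delta_k(u)|\le0.45\log n<m_{\sqrt n}$ for all $u\ge u_*$, when $n$ is large.

The second region, which occurs only for $d=2$, consists of the times for which no angle satisfies \eqref{adm}. There $k\le C(\log n)^{3/2}$. Since $h_k$ and $\bar h_k$ take values in $[0,\sqrt k]$, we have $|\Delta_k|\le C(\log n)^{3/4}$.

We have shown that $D^\pm_{n,d}=\frac2\pi m_{\sqrt n}+O_\PP(1)$. Since
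\[
\frac2\pi m_{\sqrt n}=\frac{\sqrt d}\pi\Big(\log n-\frac3{2d}\log\log n\Big)+O(1),
\]
both theorems follow.
\end{proof}

\appendix
\section{Appendix}

Here we prove three lemmas used above. The first is a version of the inversion formula of \citet{Pl}, in the notation of Section~\ref{S3}.

\begin{lem}\label{LA1}
Let $z=z_n(r)=u'+i\eta$, and suppose that $|u-u'|\le\eta$. Then
\[
|\pi\Delta_n(u)+\im F_n(z)|\le C\eta\big(s+|\xi_n(z)|\big).
\]
\end{lem}

\begin{proof}
We have $|\Delta_n'|\le\nu_n+\bar\nu_n$ and $-\im\log\bar G_n(z)=\theta$. So by \eqref{pois},
\[
I:=\int\frac{\eta\,|\Delta_n'(u'+y)|}{y^2+\eta^2}\dd y\le2\theta+|\xi_n(z)|.
\]
Integration by parts on the two half-lines gives
\[
\pi\Delta_n(u')+\im F_n(z)-\eta\re F_n'(z)=-\int\Big(\arctan\frac\eta y-\frac{\eta y}{y^2+\eta^2}\Big)\Delta_n'(u'+y)\dd y .
\]
The kernel is at most $C\eta^2/(y^2+\eta^2)$ in absolute value, so the right side is $O(\eta I)$. Also $|\Delta_n(u)-\Delta_n(u')|\le2\eta I$. Since $F_n'=-\xi_n$ and $\theta\le\pi s/2$, the lemma follows.
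\end{proof}

The second is a form of the inequality of \citet{Le}.

\begin{lem}\label{LA2}
For $l$ in a finite set, let $t_l$ be a deterministic time, let $W_l\ge0$ be $\F_{t_l}$-measurable, and let $Z_l\ge0$ satisfy $\E[Z_l\mid\F_{t_l}]\le W_l$. Then, for $0<q<1$,
\[
\E\Big(\sum_lZ_l\Big)^q\le\frac{2-q}{1-q}\,\E\Big(\sum_lW_l\Big)^q .
\]
\end{lem}

\begin{proof}
Order the indices so that $t_l$ is nondecreasing, and put $W=\sum_lW_l$. For $x>0$, the event $B_l=\{\sum_{l'\le l}W_{l'}\le x\}$ belongs to $\F_{t_l}$. Hence
\[
\PP\Big(\sum_lZ_l>x\Big)\le\PP(W>x)+\frac1x\,\E\sum_lZ_l\one(B_l)\le\PP(W>x)+\frac1x\,\E\min\{W,x\}.
\]
Integrate against $qx^{q-1}\dd x$.
\end{proof}

For the last lemma, let $\Gamma$ be a centered Gaussian field on $V=\{0,\dots,N-1\}^d$, $d\in\{1,2\}$, with
\[
\Big|\operatorname{Cov}(\Gamma_l,\Gamma_{l'})-\frac12\log\frac N{1+|l-l'|}\Big|\le C_0\qquad\text{for all }l,l'\in V.
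\]
Then $\sqrt2\,\Gamma$ satisfies Assumptions (A.0) and (A.1) of \citet{DRZ}, with constants depending only on $C_0$. Their Proposition~1.1 states, in our normalization, that
\begin{equation}\label{drz}
\PP\Big(\max_{l\in B}\Gamma_l\ge m_N+x-y\Big)\le C\Big(\frac{|B|}{|V|}\Big)^{1/2}xe^{-2\sqrt d\,(x-y)}
\end{equation}
for all $B\subset V$, $x\ge1$ and $y\ge0$. Their Theorem~1.2 and Lemma~2.1 state that $\max_l\Gamma_l-m_N$ is tight, with a bound on the lower tail that depends only on these constants.

\begin{lem}\label{LA3}
Uniformly over such fields, $\max_l\Gamma_l-m_N$ is tight and $\E e^{\Psi_8(\Gamma)}\le Ce^{m_N}$. The constants depend only on $C_0$.
\end{lem}

\begin{proof}
Only the second claim needs proof. Let $(E_l)_{l\in V}$ be independent standard exponential variables, independent of $\Gamma$, and put $B_i=\{l:E_l\le e^{-i}\}$. Given $\Gamma$, with probability $1-e^{-1}>1/2$ some $l$ satisfies $E_l\le e^{8(\Gamma_l-\Psi_8(\Gamma))}$. Such an $l$ belongs to $B_i\setminus B_{i+1}$ for some $i\ge0$, and then $\Gamma_l\ge\Psi_8(\Gamma)-(i+1)/8$. Since $\E(|B_i|/|V|)^{1/2}\le e^{-i/2}$, \eqref{drz} gives, for $x\ge1$,
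\[
\PP\big(\Psi_8(\Gamma)\ge m_N+x\big)\le Cxe^{-2\sqrt d\,x}\sum_{i\ge0}e^{-i/2+\sqrt d\,(i+1)/4}\le Cxe^{-2x}.
\]
Integrating this tail bound completes the proof.
\end{proof}

\end{document}
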